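# Optimal isobarycentric inequalities and an improved Milman–Pajor inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large can a set with a prescribed barycenter be? We answer this up to absolute constants for every log-concave measure. For the cube we prove a sharp monotonicity theorem. It raises the exponent in the Henk–Pollehn inequality from $1/2$ to the optimal value $1$, and it proves two conjectures of Gilboa, Haim-Kislev and Slomka. We also prove that $|K\cap(-K)|\ge(16/27)^n|K|$ for every convex body $K\subset\mathbb R^n$ with barycenter $0$.

## 1. Introduction

Write $|K|$ for volume and $\|x\|$ for the Euclidean norm. Let $\mu$ be an absolutely continuous probability measure on $\mathbb R^n$ with finite first moment, and let $Y\sim\mu$. Let $\Omega$ be the interior of the convex hull of its support. For $x\in\Omega$ put
$$D_\mu(x)=\sup\{\mu(A):\ \mu(A)>0,\ \mathbb E[Y\mid Y\in A]=x\}.$$
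Write $D_n$ for this function when $\mu$ is uniform on $[-1,1]^n$.

### 1.1 Previous results

Gilboa, Haim-Kislev and Slomka [GHS, Theorem 1.1] proved that half-spaces attain the supremum. They asked for estimates of its value [GHS, §5.2].

**The cube.** The Henk–Pollehn problem asks whether
$$D_n(x)<\prod_{i=1}^n(1-x_i^2)^{1/2}\qquad(x\ne0).\tag{1}$$
This is the log-Minkowski inequality for a cube and a centered convex body. It was proved for $n\le4$ in [HP], and for $x_1=\dots=x_n$ in [GHS, Theorem 1.3]. It now follows in full from the centered log-Minkowski inequality of Liu, Sun and Xiong [LSX], which builds on [O].

Two stronger statements were conjectured in [GHS] on numerical evidence. The first is that the ratio of the two sides of (1) decreases in each $|x_i|$ (§5.1). The second is inequality (3) below (Conjecture 1.5), proved there for $n=1$, and for general $n$ up to a constant factor.

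**General measures.** The Cramér transform $\Lambda^*$ of $\mu$ is defined by
$$e^{-\Lambda^*(x)}=\inf_{\xi\in\mathbb R^n}\mathbb E\,e^{\langle\xi,Y-x\rangle}.$$
Jensen's inequality gives the classical bound (cf. [C])
$$D_\mu(x)\le e^{-\Lambda^*(x)}.\tag{2}$$
Lower bounds come from Tukey's depth $q_\mu(x)\le D_\mu(x)$, the infimum of the measures of closed half-spaces containing $x$. For log-concave $\mu$, Brazitikos and Chasapis [BC] proved that $(1-\varepsilon)\log(1/q_\mu)\le\Lambda^*+C_\varepsilon$. For convex bodies, Pafis [P] compared $\log(1/q_\mu)$ with $\Lambda^*$ up to an additive $O(\log n)$.

**Symmetric subsets.** The Milman–Pajor inequality [MP] states that $|K|\le2^n|K\cap(-K)|$ for a centered convex body $K$. The version with an unspecified center is due to Stein [S]. The factor $2^n$ was improved to $2^ne^{-c\sqrt n}$ in [HSTV]. The best previous bound I know is $(2-\varepsilon)^n$ for a small absolute $\varepsilon>0$. It follows from [CHMT] and the solution of the slicing problem [KL]. The simplex is conjectured to be extremal, which would give the base $e/2$; see [GHS, §4.2].

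### 1.2 New results

Put
$$\ell(t)=\coth t-\frac1t,\qquad I(s)=\sup_{t\in\mathbb R}\Big(st-\log\frac{\sinh t}{t}\Big),\qquad \kappa_n=\frac{(n+1)^n}{n!\,e^n}\sim\frac{e}{\sqrt{2\pi n}}.$$
The Langevin function $\ell$ is the derivative of $\log(\sinh t/t)$. It is an odd bijection $\mathbb R\to(-1,1)$ with $\ell'>0$, and $I'=\ell^{-1}$.

**Theorem 1.** For $x\in(-1,1)^n$ let $R_n(x)=D_n(x)\exp\big(\sum_iI(x_i)\big)$.

**(a)** $R_n$ is strictly decreasing in each $|x_i|$. It equals $1$ at the origin and tends to $\kappa_n$ at the vertices of the cube.

**(b)** There are absolute constants $c,C>0$ such that, for all $n$ and $x$,
$$\frac{c}{1+\|x\|}\,e^{-\sum_iI(x_i)}\le D_n(x)\le\frac{C}{1+\|x\|}\,e^{-\sum_iI(x_i)}.$$

Since $\kappa_n^{1/n}\to1$, the function $e^{-I}$ is the smallest $\psi$ such that $D_n(x)\le\prod_i\psi(x_i)$ in all dimensions.

**Corollary 2.**

**(a)** The ratio $D_n(x)/\prod_i(1-x_i^2)$ is strictly decreasing in each $|x_i|$. In particular, every measurable $K\subset[-1,1]^n$ with barycenter $x\neq0$ satisfies
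$$|K|<2^n\prod_{i=1}^n(1-x_i^2).$$
The exponent $1$ cannot be increased in any dimension.

**(b)** Let $X$ be the average of $n$ independent uniform variables on $[-1,1]$. For $-1<t<1$, let $m=\mathbb E[X\mid X>t]$. Then $n(m-t)\,\ell^{-1}(m)<1$. Consequently
$$(m-t)\frac{m}{1-m^2}<\frac1{2n},\tag{3}$$
and the constant $1/(2n)$ is optimal for every $n$.

This proves both conjectures of [GHS] stated above. It also strengthens the log-Minkowski inequality for the cube. If $K\subset\prod_i[-b_i,a_i]$ has barycenter $0$, that inequality gives $|K|\le\prod_i2\sqrt{a_ib_i}$. Rescaling the box in Corollary 2(a) replaces each geometric mean by the harmonic mean:
$$|K|\le\prod_{i=1}^n\frac{4a_ib_i}{a_i+b_i}.$$

The bound $R_n\le1$ alone is an instance of (2), and it already gives the exponent $1$. The main content of Theorem 1 is the monotonicity and the exact order of $R_n$.

Now let $\mu$ be log-concave and $x\in\Omega$. The infimum defining $\Lambda^*(x)$ is attained at a unique $\xi$ (see §4). Let $\nu$ be the probability measure proportional to $e^{\langle\xi,y\rangle}\mu(dy)$, and put
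$$\sigma(x)^2=\operatorname{Var}_\nu\langle\xi,Y\rangle .$$

**Theorem 3.**

**(a)** There is an absolute constant $c>0$ such that, for every $n$, every log-concave $\mu$ and every $x\in\Omega$,
$$\frac{c}{1+\sigma(x)}\,e^{-\Lambda^*(x)}\le q_\mu(x)\le D_\mu(x)\le\min\Big\{1,\frac e{\sigma(x)}\Big\}\,e^{-\Lambda^*(x)}.$$

**(b)** If $\mu$ is uniform on a convex body, then $\kappa_n\le D_\mu\, e^{\Lambda^*}\le1$. Both constants are optimal in every dimension.

Part (a) determines both $D_\mu$ and $q_\mu$ at every point, up to a factor independent of the point, the measure and the dimension.

**Theorem 4.** Let $L\subset\mathbb R^n$ be a convex body. Every measurable $K\subset L$ of positive volume with barycenter $x$ satisfies
$$|K|\le\Big(\frac{27}{16}\Big)^n\,|L\cap(2x-L)|.$$
In particular, every centered convex body $K$ satisfies $|K\cap(-K)|\ge(16/27)^n|K|$.

Thus the base $2-\varepsilon$ drops to $27/16=1.6875$. The proof uses only the Brunn–Minkowski and Jensen inequalities. It does not reach the conjectured base $e/2\approx1.359$.

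## 2. A dual formula

Define
$$\Phi(x,\theta)=\mathbb E\big(1+\langle\theta,Y-x\rangle\big)_+,\qquad H_{x,\theta}=\{y:\ 1+\langle\theta,y-x\rangle>0\}.$$
The next lemma is the form of [GHS, Theorem 1.1] that we need. In statistics $D_\mu$ is known as zonoid depth [KM], and the one-dimensional formula is that for the buffered probability of exceedance [MU].

**Lemma 5.** For $x\in\Omega$ we have $D_\mu(x)=\min_\theta\Phi(x,\theta)$. A vector $\theta$ is a minimizer if and only if $H_{x,\theta}$ has $\mu$-barycenter $x$, and then $D_\mu(x)=\mu(H_{x,\theta})>0$. Moreover, $D_\mu$ is continuous on $\Omega$.

*Proof.* The function $(x,u)\mapsto\mathbb E\langle u,Y-x\rangle_+$ is continuous and positive on $\Omega\times S^{n-1}$. Hence $\mu(H_{x,\theta})>0$, and $\Phi(x,\theta)\ge\delta\|\theta\|$ with $\delta>0$ locally uniform in $x$. Since $\Phi$ is continuous, its minimum over $\theta$ exists and is continuous in $x$.

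Hyperplanes are $\mu$-null, so the convex function $\Phi(x,\cdot)$ is differentiable, with gradient $\int_{H_{x,\theta}}(y-x)\,d\mu$. This characterizes the minimizers.

Finally, if $A$ has barycenter $x$, then for every $\theta$,
$$\mu(A)=\int_A\big(1+\langle\theta,y-x\rangle\big)\,d\mu\le\Phi(x,\theta).$$
Equality holds when $\theta$ is a minimizer and $A=H_{x,\theta}$. ∎

## 3. Monotonicity in the cube

In this section $Y=(U_1,\dots,U_n)$ is uniform on $[-1,1]^n$. The key lemma compares the barycenter of a cap with its normal vector, one coordinate at a time.

**Lemma 6.** Suppose that $H_{x,\theta}\cap[-1,1]^n$ has barycenter $x$, and that $x_i>0$. Then $\theta_i>\ell^{-1}(x_i)$.

*Proof.* Put $t=\theta_i$ and $D=D_n(x)$. If $t\le0$, then $\Pr(Y\in H_{x,\theta}\mid U_i=u)$ is nonincreasing in $u$, which forces $x_i\le0$. So $t>0$. Define
$$W=1-\langle\theta,x\rangle+\sum_{j\ne i}\theta_jU_j,\qquad\varphi(u)=\mathbb E(W+u)_+ .$$

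The positive part of an affine function is log-concave. Marginals of log-concave functions are log-concave by Prékopa's theorem, so $\varphi$ is log-concave. It is also Lipschitz and piecewise polynomial, since it is obtained from $u_+$ by a shift and finitely many moving averages. Almost everywhere, $\varphi'(u)=\Pr(W+u>0)$.

Let $a=\varphi(-t)$ and $b=\varphi(t)$. Lemma 5 gives two expressions for $D$:
$$D=\Pr(W+tU_i>0)=\frac{b-a}{2t},\qquad D=\mathbb E(W+tU_i)_+=\frac1{2t}\int_{-t}^t\varphi .$$
Hence
$$\int_{-t}^t\varphi=b-a>0.\tag{4}$$
Integration by parts gives
$$x_iD=\frac1{2t^2}\int_{-t}^tu\,\varphi'(u)\,du=\frac{t(a+b)-(b-a)}{2t^2}.$$
Dividing by $D$, we obtain
$$x_i=\frac{b+a}{b-a}-\frac1t.\tag{5}$$

If $a=0$, then $x_i=1-1/t<\ell(t)$, as required. If $a>0$, log-concavity gives
$$\varphi(u)\ge a^{(t-u)/(2t)}\,b^{(t+u)/(2t)}\qquad(|u|\le t).$$
The right side is a nonconstant exponential, so it is not identically equal to the piecewise polynomial $\varphi$. Integrating and using (4),
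$$b-a>\frac{2t\,(b-a)}{\log(b/a)}.$$
Thus $b/a>e^{2t}$, which means that $(b+a)/(b-a)<\coth t$. By (5), $x_i<\ell(t)$. ∎

**Proof of Theorem 1(a).** The function $R_n$ is continuous and even in each variable, and $R_n(0)=1$.

Suppose that $x_i>0$, and let $\theta$ minimize $\Phi(x,\cdot)$. As $h\downarrow0$, Lemma 5 gives
$$D_n(x+he_i)\le\Phi(x+he_i,\theta)=D_n(x)\,(1-h\theta_i)+o(h).$$
By Lemma 6,
$$\limsup_{h\downarrow0}\frac{\log R_n(x+he_i)-\log R_n(x)}h\le-\theta_i+\ell^{-1}(x_i)<0 .$$
A continuous function on $[0,1)$ whose upper right Dini derivative is negative throughout $(0,1)$ is strictly decreasing. This proves the monotonicity.

Now let $x_i=1-\varepsilon_i$ with $0<\varepsilon_i\le2/(n+1)$, and take $\theta_i=1/\varepsilon_i$. In the coordinates $z_i=1-y_i$, the set $H_{x,\theta}\cap[-1,1]^n$ is the simplex
$$\Big\{z\in[0,\infty)^n:\ \sum_i z_i/\varepsilon_i<n+1\Big\}.$$
Its barycenter is $(\varepsilon_1,\dots,\varepsilon_n)$. Lemma 5 therefore gives
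$$D_n(x)=\frac{(n+1)^n}{2^n\,n!}\prod_i\varepsilon_i .$$
As $t\to\infty$, we have $1-\ell(t)\sim1/t$ and $I(\ell(t))=\log(2t)-1+o(1)$. So $e^{I(1-\varepsilon)}\sim2/(e\varepsilon)$ as $\varepsilon\downarrow0$. Hence $R_n\to\kappa_n$ at the vertex. ∎

**Proof of Corollary 2.** Direct differentiation gives
$$0<\ell'(t)=1-\ell(t)^2-\frac{2\ell(t)}t\qquad(t>0).$$
With $s=\ell(t)$, this says that
$$I'(s)=\ell^{-1}(s)>\frac{2s}{1-s^2}\qquad(0<s<1).\tag{6}$$

(a) By (6), $e^{-I(s)}/(1-s^2)$ decreases on $[0,1)$. Multiplying $R_n$ by these factors proves the monotonicity. Comparing with $x=0$ gives the inequality.

The box $[2s-1,1]\times[-1,1]^{n-1}$ has barycenter $se_1$ and volume $2^n(1-s)$. Letting $s\to1$ rules out every exponent larger than $1$.

(b) We have $\max(t,0)<m<1$. Put $x=(m,\dots,m)$, and let $\theta_i=1/(n(m-t))$ for all $i$. Then
$$H_{x,\theta}=\Big\{y:\ \frac1n\sum_iy_i>t\Big\}.$$
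By symmetry, its intersection with the cube has barycenter $x$. Lemma 6 and (6) give
$$\frac1{n(m-t)}>\ell^{-1}(m)>\frac{2m}{1-m^2},$$
which proves both inequalities.

For $t>1-2/n$ the cap is a simplex, and $m-t=(1-m)/n$. The left side of (3) is then $m/(n(1+m))$. It tends to $1/(2n)$ as $t\to1$. ∎

## 4. Log-concave measures

We use exponential tilting, as in the Bahadur–Rao theorem [BR]. Two standard facts about log-concave densities take the place of the local limit theorem [LV, Lemma 5.5 and Theorem 5.14].

- **(F1)** A log-concave probability density on $\mathbb R$ with variance $\sigma^2$ is bounded by $1/\sigma$.
- **(F2)** There are absolute constants $r_0,c_0>0$ with the following property. Every log-concave probability density on $\mathbb R^2$ with mean $0$ and identity covariance is at least $c_0$ on the disc $B=\{\|p\|\le r_0\}$.

**Proof of Theorem 3(a).** The function $\xi\mapsto\mathbb Ee^{\langle\xi,Y-x\rangle}$ is lower semicontinuous, and strictly convex where it is finite. It dominates $\Phi(x,\xi)$, so it tends to infinity with $\|\xi\|$. It therefore has a unique minimizer $\xi$.

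The tilted measure $\nu$ is a log-concave probability measure, so its Laplace transform is finite near $0$. We may thus differentiate at the minimizer, and we find that $\nu$ has barycenter $x$. Put $Z=\langle\xi,Y-x\rangle$ and $\sigma=\sigma(x)$. Then
$$d\mu=e^{-\Lambda^*(x)}\,e^{-Z}\,d\nu.\tag{7}$$

*Upper bound.* By Lemma 5 and (7),
$$D_\mu(x)\le\Phi(x,\xi)=e^{-\Lambda^*(x)}\,\mathbb E_\nu\big[(1+Z)_+e^{-Z}\big].$$
The function $(1+z)_+e^{-z}$ is at most $1$, and its integral over $\mathbb R$ is $e$. By (F1), the expectation is at most $\min\{1,e/\sigma\}$.

*Middle inequality.* Every $H_{x,\theta}$ contains a closed half-space containing $x$. So $q_\mu(x)\le D_\mu(x)$ by Lemma 5.

*Lower bound.* Fix $\eta\neq0$ and let $T=\langle\eta,Y-x\rangle$. By (7),
$$\mu(T\ge0)\ge e^{-\Lambda^*(x)-1}\,\nu(T\ge0,\ Z\le1).\tag{8}$$

Choose a two-dimensional space of linear functions of $Y-x$ that contains $T$ and $Z$. If $n=1$, first adjoin an independent standard Gaussian coordinate. Let $V=(V_1,V_2)$ be an orthonormal basis of this space in $L^2(\nu)$.

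Under $\nu$, the vector $V$ is log-concave, with mean $0$ and identity covariance. There are unit vectors $z,w\in\mathbb R^2$ such that $Z=\sigma\langle z,V\rangle$ and $T$ is a positive multiple of $\langle w,V\rangle$. By (F2),
$$\begin{aligned}
\nu(T\ge0,\ Z\le1)&\ge c_0\,\big|\{p\in B:\ \langle w,p\rangle\ge0,\ \sigma\langle z,p\rangle\le1\}\big|\\
&\ge c_0\Big(\tfrac12|B|-\big|\{p\in B:\ \sigma\langle z,p\rangle>1\}\big|\Big)\\
&=c_0\,\big|\{p\in B:\ \langle z,p\rangle\ge0,\ \sigma\langle z,p\rangle\le1\}\big|\\
&\ge\frac{c_1}{1+\sigma},
\end{aligned}$$
where $c_1>0$ is absolute. Insert this in (8) and take the infimum over $\eta$. ∎

**Proof of Theorem 1(b).** For the cube,
$$\Lambda^*(x)=\sum_iI(x_i),\qquad \xi_i=\ell^{-1}(x_i),\qquad \sigma(x)^2=\sum_i\xi_i^2\,\ell'(\xi_i).$$
The function $t^2\ell'(t)/\ell(t)^2$ is continuous and positive on $(0,\infty)$. It tends to $3$ at $0$ and to $1$ at infinity, so it lies between two positive constants. Hence $c'\|x\|\le\sigma(x)\le C'\|x\|$ with absolute $c',C'>0$. Now apply Theorem 3(a). ∎

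**Proof of Theorem 3(b).** The upper bound is (2), and Theorem 1(a) shows that both constants are optimal. For the lower bound we compare with a cone, as in Grünbaum's inequality.

Let $\mu$ be uniform on $L$, let $D=D_\mu(x)$, and let $\theta$ minimize $\Phi(x,\cdot)$. If $\theta=0$, then $D=1$ and there is nothing to prove. Otherwise let $f$ be the density of $T=\langle\theta,Y-x\rangle$. By Brunn's theorem, $f^{1/(n-1)}$ is concave on its support. For $n=1$, $f$ is constant on its support.

The convex body $K=L\cap\overline{H_{x,\theta}}$ has barycenter $x$, and $T\ge-1$ on $K$. The Minkowski–Radon inclusion $x-K\subset n(K-x)$ gives $T\le n$ on $K$, and hence on $L$. So Lemma 5 gives
$$\int_{-1}^nf(t)\,dt=D,\qquad\int_{-1}^ntf(t)\,dt=0.$$
The function
$$f_0(t)=\frac{Dn\,(n-t)^{n-1}}{(n+1)^n}\qquad(t<n)$$
satisfies the same two identities. Thus $f-f_0$ is orthogonal to affine functions on $(-1,n)$. We claim that
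$$\int_{-\infty}^ne^tf(t)\,dt\le\int_{-\infty}^ne^tf_0(t)\,dt.\tag{9}$$

If $f=f_0$ almost everywhere on $(-1,n)$, then concavity gives $f\le f_0$ on $(-\infty,-1)$, and (9) follows.

Otherwise, concavity and the equality of the masses show that $\{t<n:f(t)>f_0(t)\}$ is an interval with endpoints $\alpha<\beta$, where $\beta>-1$. If $\alpha\le-1$, then $(t-\beta)(f-f_0)$ is nonpositive on $(-1,n)$ and has integral zero. This forces $f=f_0$ almost everywhere there, a contradiction. So $\alpha>-1$, and $f\le f_0$ on $(-\infty,-1)$.

Let $A$ be the affine function that agrees with $e^t$ at $\alpha$ and $\beta$. Then $(e^t-A(t))(f-f_0)\le0$, so $\int_{-1}^ne^t(f-f_0)\,dt\le0$. This proves (9).

The right side of (9) equals $D/\kappa_n$. The left side is $\mathbb Ee^T\ge e^{-\Lambda^*(x)}$. ∎

## 5. Proof of Theorem 4

Stein's bound comes from counting pairs of points of $L$. We count parallelograms in $L$, in two ways, with an exponential weight that fixes the center of symmetry.

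The barycenter $x$ is an interior point of $L$. Translate so that $x=0$, and put
$$v(m)=|\{w:\ m+w\in L,\ m-w\in L\}|=|L\cap(2m-L)|.$$
The values of $v$ are volumes of parallel sections of a convex set in $\mathbb R^{2n}$. So $v$ is log-concave, by the Brunn–Minkowski inequality. It is positive near $0$, and hence there is $\eta\in\mathbb R^n$ such that
$$v(m)\le v(0)\,e^{\langle\eta,m\rangle}\qquad\text{for all }m.\tag{10}$$
Define
$$F=\int_Le^{-\langle\eta,y\rangle}\,dy,\qquad J=\iiint\mathbf 1\{p\pm u\in L,\ q\pm u\in L\}\;e^{-\frac32\langle\eta,\,p+q\rangle}\,dp\,dq\,du .$$
The indicator requires all four points to lie in $L$. Since $K$ has barycenter $0$, Jensen's inequality gives
$$|K|\le\int_Ke^{-\langle\eta,y\rangle}\,dy\le F.\tag{11}$$

**Upper bound for $J$.** Substitute
$$a=p+u,\qquad b=q-u,\qquad w=\frac{p-q}2-u .$$
Then $dp\,dq\,du=2^{-n}\,da\,db\,dw$. With $m=(a+b)/2=(p+q)/2$, the four points are $a$, $b$, $m+w$ and $m-w$. Integrating over $w$ and using (10),
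$$J=2^{-n}\int_L\int_Lv\Big(\frac{a+b}2\Big)\,e^{-\frac32\langle\eta,\,a+b\rangle}\,da\,db\le2^{-n}\,v(0)\,F^2.\tag{12}$$

**Lower bound for $J$.** For fixed $p$ and $q$, let
$$Q_{p,q}=\Big\{z\in L:\ \frac{3p-z}2\in L,\ \ \frac{3q-z}2\in L\Big\}.$$
Take $z,z'\in Q_{p,q}$ and put $u=(z'-z)/3$. By convexity,
$$p+u=\frac23\cdot\frac{3p-z}2+\frac13z'\in L,\qquad p-u=\frac23\cdot\frac{3p-z'}2+\frac13z\in L .$$
The same holds with $q$ in place of $p$. Thus the set of admissible $u$ contains $\frac13(Q_{p,q}-Q_{p,q})$. By the Brunn–Minkowski inequality, its volume is at least $(2/3)^n|Q_{p,q}|$. Therefore
$$J\ge\Big(\frac23\Big)^n\iiint\mathbf 1\{z\in Q_{p,q}\}\;e^{-\frac32\langle\eta,\,p+q\rangle}\,dp\,dq\,dz .$$

For fixed $z$, substitute $p=(2y_1+z)/3$ and $q=(2y_2+z)/3$. The Jacobian is $(2/3)^{2n}$. The condition $z\in Q_{p,q}$ becomes $y_1,y_2,z\in L$, and $\frac32(p+q)=y_1+y_2+z$. The integral factors, and we get
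$$J\ge\Big(\frac8{27}\Big)^nF^3.\tag{13}$$

Combining (11), (12) and (13),
$$|K|\le F\le\Big(\frac{27}{16}\Big)^nv(0)=\Big(\frac{27}{16}\Big)^n\,|L\cap(-L)|.$$
The last assertion of the theorem is the case $K=L$. ∎
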